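# An Optimal Randomized Strategy for Non-Clairvoyant Flow Time Scheduling on Parallel Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $n$ jobs with unknown processing times arrive over time and must be scheduled preemptively on $m$ identical machines so as to minimize the total flow time. The best known competitive ratio for this problem has been $O(\log n\cdot\log(n/m))$, shown by Becchetti and Leonardi in 2001. We give a randomized strategy with competitive ratio $O(\log(2+n/m))$. This is optimal up to a constant factor for every $m$. For $m\ge2$ it matches the lower bound of Leonardi and Raz for online algorithms that know the processing times. The strategy extends randomized multilevel feedback by a rule that empties a level whenever enough machine time has bypassed it, and by queues that are served from both ends for random amounts of time.

## 1 Introduction

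The flow time of a job is the time between its release and its completion. Minimizing the total flow time on $m$ identical machines with preemption, denoted by $\mathrm P\mid r_j,\mathrm{pmtn}\mid\sum F_j$, is a basic model of processor scheduling. On one machine, the Shortest Remaining Processing Time rule (SRPT) is optimal [15]. For $m\ge2$, Leonardi and Raz [13] showed that SRPT is $O(\log(n/m))$-competitive and that no online algorithm does asymptotically better.

SRPT needs the processing times. In the *non-clairvoyant* model of Motwani, Phillips, and Torng [14], a processing time is revealed only when the job completes. On one machine, deterministic strategies then have competitive ratio $\Omega(n^{1/3})$, and randomized ones $\Omega(\log n)$ [14]. Kalyanasundaram and Pruhs [12] introduced the Randomized Multilevel Feedback algorithm (RMLF). Becchetti and Leonardi [3] proved that it is $O(\log n)$-competitive on one machine and $O(\log n\cdot\log\min\{n/m,\,p_{\max}/p_{\min}\})$-competitive on $m$ machines. The latter bound is the product of the loss from unknown processing times and the loss from parallel machines. It has remained the best known, see e.g. [6, 7], leaving open whether the two losses really multiply.

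Our starting point is the work of Jäger, Sagnol, Schmidt genannt Waldschmidt, and Warode [9]. For total weighted completion time on one machine, they tightly analyzed strategies that try jobs for geometrically increasing random durations or that favor jobs with little elapsed time. They point to release dates and parallel machines as the next settings in which tight bounds are wanted. We treat both at once, in the preemptive model and for the more demanding flow time objective.

**Our Contribution.** We introduce the *flushing strategy* $\mathfrak F$ and show that the two losses do not multiply. The model is that of [3]. In particular, the adversary is oblivious and some positive lower bound on the processing times is known. The strategy does not know $n$ and uses no additional speed or machines.

**Theorem 4.6.** *$\mathfrak F$ is $O(\log(2+n/m))$-competitive for $\mathrm P\mid r_j,\mathrm{pmtn}\mid\sum F_j$.*

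**Corollary 4.7.** *For every $m\ge1$, the optimal competitive ratio of randomized non-clairvoyant strategies is $\Theta(\log(2+n/m))$. For $m\ge2$, it is within a constant factor of the optimal ratio of clairvoyant online algorithms.*

Informally, the earlier product arises as follows. Multilevel feedback sorts jobs into levels by their elapsed time. Random thresholds ensure that a waiting job typically still needs a $1/\log n$ fraction of its level's time quantum. On parallel machines, the strategy may lag behind the optimum by $m$ quanta on every level. This lag can be spread over $m\log n$ nearly finished jobs per level.

Our first step reduces the lag. Whenever levels $0,\dots,k$ have left $m2^k$ units of machine time unused, we *flush* level $k$ by moving its few jobs one level up. The lag then drops to $O(m2^k)$, although the quantum can be of order $2^k\log(n/m)$ (Lemma 4.1).

A flushed job has not passed a random threshold, so it may be nearly finished. Our second step prevents such jobs from accumulating. We keep them in a reserve queue whose newest jobs are served for random durations and whose oldest jobs receive the remaining capacity. The main technical statement, Lemma 4.3, shows that a suitable multi-scale choice of these durations leaves an interrupted job with substantial remaining work, whatever the processing times are.

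**Related Work.**

*Flow time.* Logarithmic ratios for clairvoyant algorithms are attainable even without migration [1]. Non-clairvoyant algorithms become constant-competitive with speed $1+\varepsilon$ [4, 11]. On one machine the same holds if a job's size is revealed when a constant fraction of it remains [6]. Multilevel feedback goes back to [5]. Our exponential thresholds are a rescaled version of those in [12]. Bounding the number of unfinished jobs through their remaining volume, and doing so only while all machines are busy, follows [3, 13]. To our knowledge, flushing and the reserve queues are new.

*Completion time.* For weighted completion time with release dates, the optimal non-clairvoyant ratio on one machine is $2$ [9, 14]. On unrelated machines, Proportional Fairness is $2$-competitive without release dates and $3$-competitive with them [10].

*Further related work.* Bansal, Kamphorst, and Zwart [2] analyzed RMLF in single-server queues and removed the lower bound on job sizes in that setting. For Poisson arrivals and a known size distribution, Scully, Grosof, and Harchol-Balter [16] bounded the loss from multiple servers additively.

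## 2 Preliminaries

An instance consists of jobs $j\in[n]$ with release dates $0\le r_1\le\dots\le r_n$ and processing times $p_j$. A job is unknown before its release. It may be preempted and resumed on any machine, but it uses at most one machine at a time. We choose the time unit so that $p_j\ge1$ for all $j$. This is the assumption of a known lower bound made in [3], see also [2]. Our guarantee does not depend on how crude that bound is.

We write $Y_j(t)$ for the time for which $\mathfrak F$ has processed $j$ up to time $t$, and $P:=\sum_jp_j$. A job is *alive* if it is released and unfinished. The total flow time of a schedule is the integral over time of the number of alive jobs. We fix an optimal offline schedule with cost $\mathrm{OPT}$ and denote by $X(t)$ its set of alive jobs at time $t$. Thus,
$$\mathrm{OPT}=\int_0^\infty|X(t)|\,\mathrm dt\ \ge\ P.$$
A randomized strategy is *$c$-competitive* if its expected cost is at most $c\cdot\mathrm{OPT}$ on every fixed instance. We use the following known lower bounds. They are unaffected by our choice of time unit, because instances can be rescaled.

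**Proposition 2.1** ([13, 14]). *For $m=1$, every randomized non-clairvoyant strategy has competitive ratio $\Omega(\log n)$. For $m\ge2$, every randomized online algorithm, even a clairvoyant one, has competitive ratio $\Omega(\log(n/m))$.*

## 3 The Flushing Strategy

### 3.1 Levels

When job $j$ is released, we draw an independent exponential random variable $\xi_j$ with mean $1$ and set
$$\lambda_j:=2+2\ln\lceil j/m\rceil,\qquad \beta_j:=\max\{1,\lambda_j-\xi_j\},\qquad \theta_{j,k}:=2^k\beta_j\quad(k\ge0).$$
Let $\theta_{j,-1}:=0$ and $\lambda:=\lambda_n$. Note that $1\le\beta_j\le\lambda$.

The alive jobs are kept in *feedback queues* $Q_k$ and *reserve queues* $R_k$, with priority order
$$Q_0,\ R_1,\ Q_1,\ R_2,\ Q_2,\ \dots$$
In this order, each queue takes one machine per job until no machine is left. Hence no machine idles while a job waits. A feedback queue runs its jobs of smallest index. The rule for reserve queues is given in Section 3.2.

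*Level $k$* consists of $R_k$ and $Q_k$, where $R_0:=\emptyset$. Let $n_k(t)$ be the number of jobs in levels $0,\dots,k$. The machine time that these levels have left unused is
$$\Gamma_k(t):=\int_0^t\bigl(m-n_k(u)\bigr)^+\,\mathrm du.$$
Jobs move according to three rules.

1. A released job enters $Q_0$.
2. An unfinished job $j$ in $Q_k$ or $R_{k+1}$ moves to $Q_{k+1}$ when $Y_j$ reaches $\theta_{j,k}$.
3. Whenever $\Gamma_k$ reaches a new positive multiple of $m2^k$, level $k$ is *flushed*: all its jobs move to $R_{k+1}$.

Simultaneous events are handled in the following order: completions, moves by rule 2, flushes by increasing level, the lane operations of Section 3.2, and releases. The state at time $t$ is the state after all events at $t$.

Jobs never move to an earlier queue. A job in $Q_k$ satisfies $\theta_{j,k-1}\le Y_j<\theta_{j,k}$, and a job in $R_k$ satisfies $Y_j<\theta_{j,k-1}$. Since $\Gamma_k$ grows at rate at most $m$, and only while $n_k<m$, we also have the following property.

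**(F)** Flushes of level $k$ are at least $2^k$ time units apart. Immediately before each of them, levels $0,\dots,k$ contain fewer than $m$ jobs.

### 3.2 Reserve Queues

Fix $k\ge1$ and let $\mu:=2^{k-1}$. The queue $R_k$ has $m$ *lanes*. Lane $i\in[m]$ is *enabled* at time $t$ if $n_{k-1}(t)<i$, and its *clock* measures the total time for which it has been enabled. The number of enabled lanes equals the number of machines available to $R_k$, and the clocks sum to $\Gamma_{k-1}$.

Jobs entering $R_k$ are appended to a *list*, with ties broken by index. This defines their *order of entry*. When the clock of a lane reaches $a\mu$ for an integer $a\ge1$, the lane removes the first job from the list and makes it its *item* $a$. If the list is empty, item $a$ is a dummy. Ties between lanes are broken by index. A job keeps its place in the list, or as an item, even after it has left $R_k$.

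Each lane has an independent infinite string $\sigma$ of fair bits, read as a binary number starting from the least significant bit. Let $h_a$ be the number of trailing zeros of $a+\sigma$. Almost surely, each $h_a$ is finite and is determined by finitely many bits. We use two properties.

**(H1)** $\Pr[h_a=h]=2^{-h-1}$ for all $a\ge1$ and $h\ge0$.

**(H2)** For every $h$, the indices $a$ with $h_a\ge h$ form a residue class modulo $2^h$. In particular, between two indices with the same value lies an index with a larger value.

Define
$$\ell_a:=\frac{\mu}{10}\,2^{h_a/3},\qquad S_1:=\mu,\qquad S_{a+1}:=\max\{(a+1)\mu,\ S_a+\ell_a\},$$
and draw $G_a$ independently and uniformly from $[0,\ell_a]$. When its clock reaches $S_a$, the lane pushes item $a$ onto its *stack*. While the lane is enabled and its clock lies in $[S_a,S_a+G_a)$, it *nominates* the topmost job of its stack that is still in $R_k$, if there is one.

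The queue $R_k$ runs all nominated jobs. It gives its remaining machines to its other jobs in order of entry, and we say that these run as *fillers*.

This completes the description of $\mathfrak F$. It is non-clairvoyant and performs finitely many operations in every bounded time interval.

## 4 Tight Analysis of the Flushing Strategy

We fix a time $t$ and write $X:=X(t)$ and $Y_j:=Y_j(t)$. Queues are considered at time $t$ unless stated otherwise. Define the absolute constants
$$\kappa:=\prod_{h\ge0}\bigl(1+2^{-h/6}\bigr)<\infty,\qquad\varepsilon:=\frac1{4\kappa},\qquad\delta:=\frac{\varepsilon}{20}.$$
Let $\Lambda_k$ be the number of jobs in levels $0,\dots,k$ whose remaining processing time is at least $\delta2^k$. We first bound $\Lambda_k$ by a volume argument. We then show that $Q_k$ and $R_k$ have expected length $O(m+\mathbb E[\Lambda_k])$.

### 4.1 The Remaining Volume

**Lemma 4.1.** *For every $k\ge0$ and every outcome of the random choices,*
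$$\Lambda_k\le|X|+\frac1\delta\Biggl(4m+2^{-k}\sum_{j\in X:\,Y_j<2\theta_{j,k}}Y_j\Biggr).$$

*Proof.* Let $u_{k+1}:=t$. For $i=k,\dots,0$, let $u_i$ be the last time at or before $u_{i+1}$ at which level $i$ is flushed, or $0$ if there is none. Let $s:=u_0$ and $J:=\{j: s\le r_j\le t\}$.

We claim that from time $u_i$ on, levels $0,\dots,i$ contain no job released before $s$. This is trivial if $s=0$. Otherwise, all of $u_0,\dots,u_k$ are flush times. The flush at $u_0$ empties level $0$. Inductively, when level $i$ is flushed at $u_i$, no job released before $s$ is in a lower level, and the flush removes those in level $i$. This proves the claim.

Hence, during $[u_i,u_{i+1})$, exactly $m-(m-n_i)^+$ machines process jobs of $J$ that are in levels $0,\dots,i$. Over this interval $\Gamma_i$ grows by less than $m2^i$. A job $j$ receives at most $\min\{Y_j,\theta_{j,k}\}$ processing while in levels $0,\dots,k$. Summing over $i$ gives
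$$\sum_{j\in J}\min\{Y_j,\theta_{j,k}\}\ge m(t-s)-m2^{k+1}.\tag{1}$$
Since $\sum_{j\in J}Y_j\le m(t-s)$, it follows that
$$\sum_{j\in J}(Y_j-\theta_{j,k})^+\le m2^{k+1}.\tag{2}$$
The optimal schedule processes all of $J\setminus X$ within $[s,t]$, so $\sum_{j\in J\setminus X}p_j\le m(t-s)$. Together with (1), this yields
$$\sum_{j\in J\setminus X}(p_j-Y_j)\le m2^{k+1}+\sum_{j\in J\cap X}\min\{Y_j,\theta_{j,k}\}.$$
If $Y_j\ge2\theta_{j,k}$, then $\theta_{j,k}\le Y_j-\theta_{j,k}$. By (2), such jobs contribute at most $m2^{k+1}$ to the last sum. Therefore,
$$\sum_{j\in J\setminus X}(p_j-Y_j)\le m2^{k+2}+\sum_{j\in X:\,Y_j<2\theta_{j,k}}Y_j.$$
Every job counted by $\Lambda_k$ belongs to $J$. It either lies in $X$ or contributes at least $\delta2^k$ to the left-hand side. ∎

### 4.2 The Feedback Queues

**Lemma 4.2.** *For every $k\ge0$, we have $\mathbb E[|Q_k|]\le7m+6\,\mathbb E[\Lambda_k]$.*

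*Proof.* Let $j^*$ be the largest index of a job that, by time $t$, has been processed in $Q_k$ or flushed out of level $k$. Set $j^*:=0$ if there is none.

At most $m$ jobs of index at most $j^*$ are in levels $0,\dots,k$ at time $t$. Indeed, all jobs of such an index had been released when $j^*$ was processed in $Q_k$ or flushed. In the first case, those among them in levels $0,\dots,k$ were all running. In the second case, (F) applies.

A job $j>j^*$ has never been above level $k$ and satisfies $Y_j\le\theta_{j,k-1}$. For $k=0$, such a job in $Q_0$ has remaining time $p_j\ge1$, so $|Q_0|\le m+\Lambda_0$.

Now let $k\ge1$. Call a job $j$ with $r_j\le t$ a *survivor* if $p_j>\theta_{j,k-1}$, and *good* if $p_j\ge\theta_{j,k-1}+2^{k-1}$. Both events depend only on $\xi_j$. Every job in $Q_k$ is a survivor, and every good job $j>j^*$ is counted by $\Lambda_k$.

A survivor with $p_j<2^k$ has $\beta_j<2$. The expected number of these survivors is at most
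$$\sum_je^{2-\lambda_j}=\sum_j\lceil j/m\rceil^{-2}\le2m.$$
For a job with $p_j\ge2^k$, let $c_j:=\lambda_j-p_j/2^{k-1}$. The job is a survivor if and only if $\xi_j>c_j$, and it is good if and only if $\xi_j\ge c_j+1$. Thus, conditioned on the set of survivors, those with $p_j\ge2^k$ are good independently, each with probability at least $1/e>1/3$.

List these survivors by decreasing index. Those with $j>j^*$ form an initial segment. Lemma A.1 applies to all initial segments simultaneously, so their number is at most $Z+6\Lambda_k$, where $\mathbb E[Z]\le4$. In total, $\mathbb E[|Q_k|]\le m+2m+4+6\,\mathbb E[\Lambda_k]$. ∎

### 4.3 The Reserve Queues

We first study a lane in isolation. In the *stack process* with sizes $b_1,\dots,b_M\ge0$ and service times $G_1,\dots,G_M$, step $a$ pushes an item of size $b_a$ and then serves the stack for time $G_a$. Service always reduces the residual size of the topmost item. Items of residual size $0$ are removed, and service given to an empty stack is lost.

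**Lemma 4.3.** *Let $h_1,\dots,h_M$ be non-negative integers such that between any two equal entries there is a larger one. Let the $G_a$ be independent and uniform on $[0,2^{h_a/3}]$. For any fixed sizes, the probability that the final stack has a top item of residual size at most $\varepsilon$ is at most $1/2$.*

*Proof.* For an interval $I=\{a,\dots,a'\}\subseteq[M]$ and $z\ge0$, run only the steps in $I$, starting from an empty stack and replacing the last service time $G_{a'}$ by $z$. Let $N_I(z)$ be the number of items left and $V_I(z)$ their total residual size. Then $V_I(z)=(V_I(0)-z)^+$.

Say that $I$ has *height below $h$* if $h_l<h$ for all $a\le l<a'$. Let $\kappa_h:=\prod_{0\le g<h}(1+2^{-g/6})$. We show by induction on $h$ that every interval of height below $h$ satisfies
$$\mathbb E[N_I(x)-N_I(y)]\le\kappa_h\,\mathbb E\bigl[V_I(x)-V_I(y)+\mathbf 1_{\{V_I(x)>0\}}\bigr]\qquad\text{for all }0\le x\le y.\tag{3}$$
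We will use the identity
$$\int_0^\rho\bigl(f(z)-f(z+w)\bigr)\,\mathrm dz=\int_0^w\bigl(f(z)-f(z+\rho)\bigr)\,\mathrm dz,\tag{4}$$
which holds for all $\rho,w\ge0$ and all bounded measurable $f$.

For $h=0$, the interval contains a single item, and (3) is clear. Now let $I$ have height below $h+1$ but not below $h$. Then exactly one $l\in\{a,\dots,a'-1\}$ has $h_l=h$. Split $I$ into the lower part $L:=\{a,\dots,l\}$ and the upper part $U:=\{l+1,\dots,a'\}$. Both have height below $h$. Write $G:=G_l$, $\rho:=2^{h/3}$, and $\eta:=\rho^{-1/2}$, so that $\kappa_{h+1}=(1+\eta)\kappa_h$.

Condition on $G_{l+1},\dots,G_{a'-1}$. Let $x'$ be the total service in the steps of $U$ that the items of $U$ do not use when the last service time is $x$. Define $y'\ge x'$ analogously. Both numbers are fixed by the conditioning. This unused service passes to the lower part, so
$$N_I(x)=N_U(x)+N_L(G+x'),\qquad V_I(x)=V_U(x)+V_L(G+x'),$$
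and likewise for $y$. Let
$$\Delta N:=N_L(G+x')-N_L(G+y'),\qquad\Delta V:=V_L(G+x')-V_L(G+y').$$
The functions $N_L$ and $V_L$ are independent of $G$. Applying the induction hypothesis for each value of $G$ gives
$$\mathbb E[\Delta N]\le\kappa_h\,\mathbb E\bigl[\Delta V+\mathbf 1_{\{V_L(G+x')>0\}}\bigr].\tag{5}$$
We claim that the randomness of $G$ also gives
$$\mathbb E[\Delta N]\le\kappa_h\bigl((1+\eta)\,\mathbb E[\Delta V]+\eta\bigr).\tag{6}$$
Let $w:=y'-x'$, so that $\Delta V=\min\{w,V_L(G+x')\}$. If $w\ge\sqrt\rho$, then
$$\mathbf 1_{\{V_L(G+x')>0\}}\le\eta\,\Delta V+\mathbf 1_{\{0<V_L(G+x')<\sqrt\rho\}}.$$
Given $V_L(0)$, the last event confines $G$ to an interval of length $\sqrt\rho$. It therefore has probability at most $\eta$, and (6) follows from (5). If $w<\sqrt\rho$, we apply (4), the induction hypothesis, and (4) again:
$$\begin{aligned}\mathbb E[\Delta N]&=\frac1\rho\int_0^w\mathbb E[N_L(x'+z)-N_L(x'+z+\rho)]\,\mathrm dz\\&\le\frac{\kappa_h}\rho\int_0^w\Bigl(\mathbb E[V_L(x'+z)-V_L(x'+z+\rho)]+1\Bigr)\mathrm dz=\kappa_h\Bigl(\mathbb E[\Delta V]+\frac w\rho\Bigr).\end{aligned}$$
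Since $w/\rho<\eta$, this proves (6).

We use (5) if $V_U(x)=0$, and (6) otherwise. In both cases,
$$\mathbb E[\Delta N]+\kappa_h\mathbf 1_{\{V_U(x)>0\}}\le\kappa_{h+1}\,\mathbb E\bigl[\Delta V+\mathbf 1_{\{V_I(x)>0\}}\bigr].$$
Removing the conditioning and adding inequality (3) for $U$ yields (3) for $I$ with constant $\kappa_{h+1}$. This completes the induction.

Finally, let $I=[M]$ and $\rho:=2^{h_M/3}\ge1$. If the final top item has residual size at most $\varepsilon$, then $N_I(G_M)-N_I(G_M+\varepsilon)\ge1$. By (4) and (3), the probability of this event is at most
$$\frac1\rho\int_0^\varepsilon\mathbb E[N_I(z)-N_I(z+\rho)]\,\mathrm dz\le\frac{\varepsilon\kappa(\rho+1)}\rho\le\frac12.\qquad∎$$

**Lemma 4.4.** *For every $k\ge1$, we have $\mathbb E[|R_k|]\le9m+6\,\mathbb E[\Lambda_k]$.*

*Proof.* Condition on all $\xi_j$ and on the random choices of $R_1,\dots,R_{k-1}$. Higher levels never affect lower ones, so this fixes the entire evolution of levels $0,\dots,k-1$. It therefore fixes the entries into $R_k$, the clocks of its lanes, and their items. It also fixes the *size* of each entering job $j$, defined as $\min\{p_j,\theta_{j,k-1}\}$ minus its elapsed time on entry. A job leaves $R_k$ when it has received this much processing there, unless it is flushed earlier. Dummies have size $0$.

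Call a job *touched* if by time $t$ it has run as a filler of $R_k$ or has been flushed out of $R_k$. Call a job that has entered $R_k$ *fresh* if it comes after all touched jobs in the order of entry. We divide the jobs in $R_k$ into four groups.

*Jobs that are not fresh.* Consider the last touched job in the order of entry. If it ran as a filler, then all earlier jobs still in $R_k$ were running at that moment. If it was flushed, then all earlier jobs have left $R_k$. This group thus contains at most $m$ jobs.

*Fresh jobs in the list.* Let $u\le t$ be the last time at which a lane drew a dummy, or $0$ if there is none. The list is empty at time $u$. Let $D:=\Gamma_{k-1}(t)-\Gamma_{k-1}(u)$. During $(u,t]$, level $k-1$ is flushed at most $D/(m\mu)+1$ times, so by (F) at most $D/\mu+m$ jobs join the list. The $m$ clocks advance by $D$ in total, so the lanes remove at least $D/\mu-m$ jobs. Hence the list contains at most $2m$ jobs.

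*Fresh items that have not been pushed.* By Lemma A.2, applied with time unit $\mu$, their expected number is at most $1$ per lane.

*Fresh items that have been pushed.* Fix a lane and condition also on its string $\sigma$. This fixes the number $M$ of items pushed by time $t$. Consider the stack process with the sizes of these items and the service times $G_1,\dots,G_M$, where the last service is cut off at time $t$. Let $a_1>a_2>\cdots$ be the items left in this process.

Every job pushed after a fresh job is fresh. Up to time $t$, a fresh job is processed in $R_k$ exactly when it is nominated, and it leaves $R_k$ exactly when its size is exhausted. Fresh jobs thus have the same residual sizes in the real lane and in the stack process. In particular, the pushed fresh jobs of this lane that are still in $R_k$ form an initial segment of $a_1,a_2,\dots$

For $\nu\ge1$, let $\chi_\nu:=0$ if $a_{\nu+1}$ exists and has residual size at most $\varepsilon\mu/10=\delta2^k$. Otherwise, let $\chi_\nu:=1$. We claim that
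$$\Pr[\chi_\nu=1\mid\chi_1,\dots,\chi_{\nu-1}]\ge\tfrac12.\tag{7}$$
If $a_\nu$ does not exist or equals $1$, then $\chi_\nu=1$. Otherwise, condition on the event that $a_\nu=a$ and that $\chi_1,\dots,\chi_{\nu-1}$ take given values. This event depends only on $G_a,\dots,G_M$. Since item $a$ is unfinished, nothing beneath it has been served since it was pushed. So $a_{\nu+1}$, if it exists, is the top item after step $a-1$ and still has the residual size it had then. The stack after step $a-1$ depends only on $G_1,\dots,G_{a-1}$. By (H2), Lemma 4.3 applies to it with time unit $\mu/10$, which proves (7).

The residual size of a job is at most its remaining processing time. By (7) and Lemma A.1, the length of our initial segment is therefore at most $1+Z$ plus six times the number of its jobs counted by $\Lambda_k$, where $\mathbb E[Z]\le4$. Summing over the lanes, the last group has expected size at most $5m+6\,\mathbb E[\Lambda_k]$.

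Adding the four bounds proves the lemma. ∎

### 4.4 The Total Flow Time

The three bounds combine into a guarantee for each point in time. In it, the number of levels and the parameter $\lambda$ appear as a sum.

**Lemma 4.5.** *Let $c:=64/\delta$. For every time $t$ and every fixed set of $K$ levels, the expected number of jobs in these levels is at most $c\,(K+\lambda)\,(m+|X(t)|)$.*

*Proof.* For each job $j$, the terms $2^{-k}Y_j$ with $Y_j<2\theta_{j,k}$ are smaller than $2\beta_j$ and halve from one $k$ to the next. They sum to at most $4\lambda$. By Lemma 4.1, the sum of $\Lambda_k$ over the given levels is thus at most $K|X|+4(mK+\lambda|X|)/\delta$. By Lemmas 4.2 and 4.4, the expected number of jobs is at most
$$16mK+12K|X|+\frac{48}\delta\bigl(mK+\lambda|X|\bigr)\le c\,(K+\lambda)(m+|X|).\qquad∎$$

**Theorem 4.6.** *$\mathfrak F$ is $O(\log(2+n/m))$-competitive for $\mathrm P\mid r_j,\mathrm{pmtn}\mid\sum F_j$.*

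*Proof.* If $n\le m$, no job ever waits and $\mathfrak F$ is optimal. So let $n>m$. Let $k_0$ and $k_1$ be the smallest non-negative integers with
$$\lambda2^{k_0}\ge\frac{mP}{n^2}\qquad\text{and}\qquad2^{k_1}>\frac{2P}m.$$
Then $k_0\le k_1$. Since $P\ge n>m$, we also have $2^{k_1}\le4P/m$. The number of levels from $k_0$ to $k_1$ is therefore
$$K\le3+\log_2\lambda+2\log_2(n/m).$$

*Levels below $k_0$.* Such levels exist only if $k_0\ge1$. Each job receives at most $\lambda2^{k_0-1}<mP/n^2$ processing in them. While a job is in these levels, either it runs or all machines run jobs from these levels. It thus stays there for at most $(1+n/m)\,mP/n^2\le2P/n$ time. These levels contribute at most $2P$ to the total flow time.

*Levels above $k_1$.* These contain at most $2m$ jobs at any time $t$. Indeed, fewer than $m$ jobs have $p_j>P/m$. Any other job has $p_j<\theta_{j,k_1}$, so it can rise above level $k_1$ only by a flush of that level. It waits only while all machines are busy, so its flow time is at most $p_j+P/m<2^{k_1}$. If it is alive at $t$, the flush took place in $(t-2^{k_1},t]$. By (F), there is at most one such flush, and it moves fewer than $m$ jobs.

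Now let $\mathcal T$ be the set from Lemma A.3. It depends only on the instance and satisfies $m|\mathcal T|\le9P$. At almost every time outside $\mathcal T$ some machine is idle, so all alive jobs are running. These times contribute at most $P$. For times in $\mathcal T$, we apply Lemma 4.5 to the levels $k_0,\dots,k_1$. Altogether, the expected total flow time is at most
$$3P+2m|\mathcal T|+c(K+\lambda)\int_{\mathcal T}\bigl(m+|X(t)|\bigr)\,\mathrm dt\ \le\ \bigl(21+10c(K+\lambda)\bigr)\,\mathrm{OPT}.$$
Since $K+\lambda=O(\log(2+n/m))$, the theorem follows. ∎

Together with Proposition 2.1, this determines the optimal ratio.

**Corollary 4.7.** *For every $m\ge1$, the optimal competitive ratio of randomized non-clairvoyant strategies is $\Theta(\log(2+n/m))$. For $m\ge2$, it is within a constant factor of the optimal ratio of clairvoyant online algorithms.*

## 5 Conclusion

As a function of $n$ and $m$, the best competitive ratio for total flow time on two or more identical machines has the same order with and without knowledge of the processing times. The constant in our bound is large, mainly because of Lemma 4.3, and we have not tried to optimize it.

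Our strategy migrates jobs and, like that of [3], uses a lower bound on the processing times. It would be interesting to dispense with either. The exact ratios of the kill-and-restart strategies of [9] under release dates and on parallel machines are a separate question, which our analysis does not address.

## A Technical Lemmas

**Lemma A.1.** *Let $\chi_1,\chi_2,\dots$ be a finite or infinite sequence of $\{0,1\}$-valued random variables with $\Pr[\chi_\nu=1\mid\chi_1,\dots,\chi_{\nu-1}]\ge1/3$ for all $\nu$. Then $Z:=\sup_{N\ge0}\bigl(N-6\sum_{\nu\le N}\chi_\nu\bigr)$ satisfies $\mathbb E[Z]\le4$.*

*Proof.* The conditional expectation of $2^{(1-6\chi_\nu)/3}$ is at most $2^{1/3}\bigl(\frac23+\frac13\cdot\frac14\bigr)<1$. Hence $2^{(N-6\sum_{\nu\le N}\chi_\nu)/3}$ is a non-negative supermartingale starting at $1$. The maximal inequality for such supermartingales gives $\Pr[Z\ge z]\le2^{-z/3}$. As $Z$ is integer-valued, $\mathbb E[Z]\le\sum_{z\ge1}2^{-z/3}<4$. ∎

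**Lemma A.2.** *Let $(h_a)_{a\ge1}$ satisfy (H1) and (H2). Let $S_1=1$ and $S_{a+1}=\max\{a+1,\ S_a+2^{h_a/3}/10\}$. For every fixed $\tau\ge0$, the expected number of indices $a$ with $a\le\tau<S_a$ is at most $1$.*

*Proof.* Let $A:=\lfloor\tau\rfloor$, and let $M$ be the number of indices with $S_a\le\tau$. We have to bound $\mathbb E[A-M]$. Suppose that $M<A$, and let $a\le M$ be the largest index with $S_a=a$. Since $S_{M+1}>A\ge M+1$, we have
$$A<S_{M+1}=a+\frac1{10}\sum_{l=a}^M2^{h_l/3}.$$
With $d:=A-a\ge A-M$, this implies $\sum_{l=a}^{A-1}2^{h_l/3}>10d$.

By (H2), the largest value $h$ among $h_a,\dots,h_{A-1}$ occurs exactly once. Any other value $g$ that occurs satisfies $2^g<d$, and it occurs at most $d2^{-g-1}+1\le\frac32d2^{-g}$ times. The other values therefore contribute at most $\frac32d\sum_{g\ge0}2^{-2g/3}<5d$ to the sum. Hence $d<2^{h/3}/5$.

Thus, whenever $M<A$, there is an $h$ such that $A-M<2^{h/3}/5$ and one of the at most $2^{h/3}/5$ indices in $[A-2^{h/3}/5,\,A-1]$ has value $h$. By (H1),
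$$\mathbb E[A-M]\le\sum_{h\ge0}\Bigl(\frac{2^{h/3}}5\Bigr)^22^{-h-1}=\frac1{50}\sum_{h\ge0}2^{-h/3}<1.\qquad∎$$

**Lemma A.3.** *There is a set $\mathcal T$ of measure at most $9P/m$, depending only on the instance, such that in every realization of $\mathfrak F$ almost all times at which all machines are busy belong to $\mathcal T$.*

*Proof.* Let $g(u)$ be the number of jobs $j$ with $u\in[r_j,r_j+3p_j]$, and define
$$\mathcal T:=\Bigl\{t\ :\ \int_s^tg(u)\,\mathrm du>\frac m3(t-s)\text{ for some }s<t\Bigr\}.$$
The one-sided maximal inequality [8] states that, for integrable $g\ge0$ and $\alpha>0$, the set of all $t$ with $\int_s^tg>\alpha(t-s)$ for some $s<t$ has measure at most $\frac1\alpha\int g$. Since $\int g=3P$, we get $|\mathcal T|\le9P/m$.

Fix a realization, and let $B$ be the set of times at which all machines are busy. It is a finite union of bounded intervals. Let $t$ be an interior point of $B$, and let $s<t$ be the smallest real number with $|B\cap[s,t]|\ge(t-s)/2$.

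Consider a job $j$ that is processed during $[s,t]$. If $r_j<s$, the minimality of $s$ gives $|B\cap[r_j,s]|<(s-r_j)/2$. The job runs throughout $[r_j,s]\setminus B$, so $s<r_j+2p_j$. In every case, $s_j:=\max\{s,r_j\}$ thus satisfies $s_j\le r_j+2p_j$. The processing that $j$ receives during $[s,t]$ is therefore at most
$$\min\{p_j,\ t-s_j\}\le\bigl|[s,t]\cap[r_j,r_j+3p_j]\bigr|.$$
Summing over the jobs gives $\int_s^tg\ge m\,|B\cap[s,t]|\ge m(t-s)/2$. Hence $t\in\mathcal T$. ∎
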